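\documentclass[]{article}
\usepackage{amsmath,amssymb}
\title{Values of Kazhdan constants.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\EL}{{\rm EL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\tilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{rem}{Remark}
\maketitle

\begin{abstract}
We prove that the Kazhdan constants of infinite finitely generated groups
are exactly the numbers in $[0,\sqrt2)$. All sufficiently small values
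occur already for groups with two generators.
\end{abstract}

\section{Introduction}

Let $S$ be a finite generating set of a group $G$. The {\it Kazhdan constant} is
$$
\kappa(G,S)=\inf_{\pi,\xi}\ \max_{s\in S}\|\pi(s)\xi-\xi\|,
$$
where $\pi$ ranges over unitary representations without non-zero invariant
vectors and $\xi$ over unit vectors. The group has property (T) if
$\kappa(G,S)>0$ (see \cite{BHV}). For a self-adjoint $D\in\ell^1(G)$ put
$$
\gap(G,D)=\inf_{\pi,\xi}\ \la\pi(D)\xi,\xi\ra ,
$$
with the same $\pi$ and $\xi$. For $S=S^{-1}$ and
$D=1-\frac1{|S|}\sum_{s\in S}s$ this is the {\it spectral gap} $\lambda(G,S)$.

The problem of computing Kazhdan constants goes back to Serre \cite{HV}.
Many estimates are available (for example \cite{Sh}, \cite{Kas}, \cite{FK},
\cite{KK}), and for many groups the constant can be made arbitrarily small by
changing the generators \cite{GZ}, \cite{LY}, \cite{GLY}. Exact values are rare.
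According to \cite{FK} and \cite{KK}, the only infinite groups with property
(T) for which they have been found are the $\ti A_2$-groups of Cartwright,
M\l otkowski and Steger \cite{CMS}. These values are algebraic.

Here we ask which numbers are Kazhdan constants. For other numerical invariants
of Cayley graphs a continuum of values was obtained by Erschler \cite{Er}
(growth rate), Martineau \cite{Mar} (connective constant), Tamuz and Zheng
\cite{TZ} (entropy), and Kassabov and Pak \cite{KP} (spectral radius and critical
probabilities). The method of \cite{KP} applies to every strictly monotone
parameter, and that paper raises such questions for further monotone
parameters. The Kazhdan constant is monotone under quotients, but it
vanishes on all groups of the main construction of \cite{KP}, since they map
onto the Grigorchuk group. As far as we know, it was open whether there are
uncountably many Kazhdan constants, and even whether one of them is transcendental.

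There is one evident restriction. If $G$ is infinite, then $\ell^2(G)$ has no
invariant vectors, and the indicator $\xi$ of $S\cup\{1\}$ satisfies
$\la s\xi,\xi\ra>0$ for all $s\in S$. Hence $\kappa(G,S)<\sqrt2$ and
$\lambda(G,S)<1$. We show that there are no other restrictions.

\begin{theorem}\label{all}
For every $\kappa\in(0,\sqrt2)$ there exist an infinite group $G$ and a finite
symmetric generating set $S$ such that $\kappa(G,S)=\kappa$ and
$\lambda(G,S)=\kappa^2/2$.
\end{theorem}

The number of generators can be fixed when $\kappa$ is small.

\begin{theorem}\label{two}
Every sufficiently small positive number is the Kazhdan constant of an infinite
group with respect to a generating set of two elements.
\end{theorem}

Theorem \ref{all} is deduced from the following proposition, and
Theorem \ref{two} from a version of it that is stable under perturbations.

\begin{proposition}\label{interval}
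There exist a group $F$ generated by a finite set $\A$ of involutions, positive
rational numbers $c_s$, $s\in\A$, and numbers $0<t_0<t_1$ with the following
property. For every $t\in[t_0,t_1]$ there is an infinite perfect quotient $G$
of $F$ such that $\gap(G,\sum c_s(1-s))=t$.
\end{proposition}

\begin{rem}
Our quotients depend on a sequence of digits, and we estimate from both sides
the effect of changing a remote digit. Erschler \cite{Er} uses two-sided estimates
of this kind for the effect of a long relator on the growth rate. There each
change dominates all later ones, which gives a Cantor set of values. Here the
later digits together outweigh a unit change of the current one, which gives an interval.
\end{rem}

\section{Definitions and preliminary observations}

All representations are unitary, and we often omit $\pi$. If $G$ is a quotient
of $F$, we apply $\gap(G,\cdot)$ to elements of $\ell^1(F)$ through the quotient map.
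Clearly $|\gap(G,D)-\gap(G,D')|\le\|D-D'\|_1$. The distance from a vector $\xi$
to the subspace of invariant vectors is at most
$\kappa(G,S)^{-1}\max_{s\in S}\|s\xi-\xi\|$.

For a unital ring $R$, let $\EL_3(R)$ be the group generated by the elementary
matrices $e_{ij}(r)$. Since $[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')$ for distinct
$i,j,k$, this group is perfect, and it is generated by the six matrices $e_{ij}(1)$ together with
the $e_{12}(r)$, where $r$ runs over ring generators. We use the theorem of Ershov and
Jaikin-Zapirain \cite[Theorem 1.1]{EJ}: {\it if $R$ is a finitely generated
associative unital ring, then $\EL_3(R)$ has property (T).}

The next three lemmas are standard in nature. The last one is the usual greedy
expansion of a number in a non-integer base.

\begin{lemma}\label{minimax}
$\kappa(G,S)^2=\max_w\gap\big(G,\sum_{s\in S} w_s(2-s-s^{-1})\big)$, where $w$
ranges over probability vectors.
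\end{lemma}
{\bf Proof.}
Taking direct sums, we see that the set of all vectors
$(\|s\xi-\xi\|^2)_{s\in S}$ is convex. Apply the minimax theorem to its closure.
\hfill$\square$

\begin{lemma}\label{double}
Let $G$ act doubly transitively on an infinite set $V$, with point stabilizer
$\Gamma$. Every representation of $G$ without invariant vectors is a direct sum
of copies of $\ell^2(V)$ and of a representation without $\Gamma$-invariant vectors.
\end{lemma}
{\bf Proof.}
The orbit of a $\Gamma$-invariant unit vector is an equivariant family
$(\xi_y)_{y\in V}$, and $\la\xi_y,\xi_{y'}\ra$ has the same value $c$ for all
$y\ne y'$. The averages of this family over finite sets $U$ and $U'$ have scalar product
$$
c+(1-c)\frac{|U\cap U'|}{|U||U'|}.
$$
So as $|U|\to\infty$ they converge to an invariant vector of squared norm $c$.
Hence $c=0$ and the $\xi_y$ span a copy of $\ell^2(V)$. Now take a maximal
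orthogonal family of such copies.
\hfill$\square$

\begin{definition}
Let $X=\{0,\dots,d\}^{\N}$, where $\N=\{1,2,\dots\}$. Let ${\bf 0}$ and ${\bf d}$
be the two extreme constant sequences. A real function $f$ on $X$ is {\it overlapping} if
$$
f(x_1,\dots,x_{k-1},i+1,0,0,\dots)\le f(x_1,\dots,x_{k-1},i,d,d,\dots)
$$
for all $k\ge1$, all $x_1,\dots,x_{k-1}$ and all $0\le i<d$.
\end{definition}

\begin{lemma}\label{greedy}
A continuous overlapping function takes all values in $[f({\bf 0}),f({\bf d})]$.
\end{lemma}
{\bf Proof.}
Given $t$ in this interval, we choose digits successively so that
$$
f(x_1,\dots,x_k,0,0,\dots)\le t\le f(x_1,\dots,x_k,d,d,\dots).
$$
Let $x_k$ be the least digit for which the right inequality holds. The left one
then holds by induction if $x_k=0$, and by the overlapping property otherwise.
By continuity $f(x)=t$.
\hfill$\square$

\section{The groups $G_x$}

Let $M$ be the vector space over $\F_2$ with basis $v_1,v_2,\dots$ Define
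linear maps $\tau$ and $\sigma_I$, for $I\subset\N$, by
$$
\tau v_1=0,\quad \tau v_{j+1}=v_j,\qquad
\sigma_Iv_j=\begin{cases}v_{j+1},& j\in I,\\ 0,& j\notin I.\end{cases}
$$
For $x\in X$ and $0\le i\le d$ put $I_i=\{j:x_j\ge i\}$. Thus $I_0=\N$. Let $R_x$
be the unital ring generated by $\tau,\sigma_{I_0},\dots,\sigma_{I_d}$, and let
$$
V=M^3,\qquad \Gamma_x=\EL_3(R_x),\qquad G_x=V\rtimes\Gamma_x .
$$
The element $\sigma_\N^{i-1}(1-\sigma_\N\tau)\tau^{j-1}$ sends $v_j$ to $v_i$ and
kills the other basis vectors. So $R_xv=M$ for every $v\ne0$, and elementary
operations bring any non-zero vector of $V$ to $(v_1,0,0)$. Hence the affine
action of $G_x$ on $V$ is doubly transitive, and the stabilizer of $0$ is $\Gamma_x$.

The group $G_x$ is generated by the following involutions, which we call {\it letters}:
\begin{itemize}
\item $\ell_1,\dots,\ell_7$, which are the six $e_{ij}(1)$ and $e_{12}(\tau)$;
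\item $u_i=e_{12}(\sigma_{I_i})$ for $0\le i\le d$;
\item the translation $m$ by $(v_1,0,0)$.
\end{itemize}
Let $\A$ be this alphabet, let $F$ be the free product of groups of order $2$
indexed by $\A$, and let $\pi_x$ be the representation of $F$ on $\ell^2(V)$
obtained through $G_x$. If $R_*$ is the free $\F_2$-algebra on $d+2$ variables,
then all the maps $F\to G_x$ factor through the perfect group
$G_*=R_*^3\rtimes\EL_3(R_*)$, which is generated by the corresponding letters.

The {\it level} $|y|$ of $y\in V$ is the largest $j$ such that $v_j$ occurs in a
coordinate of $y$, and $|0|=0$. Let $O_j$ be the set of vectors of level $j$, so
$|O_j|=7\cdot8^{j-1}$ for $j\ge1$. Let $\chi_j=|O_j|^{-1/2}{\bf 1}_{O_j}$.
Functions of the form $\sum\alpha_j\chi_j$ are called {\it radial}. Let $P_k$ be the
projection of $\ell^2(V)$ onto the functions supported on levels $\ge k$
(so $P_k=1$ for $k\le0$).

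Each letter changes the level by at most $1$. If $x$ and $x'$ agree at all
positions less than $k$, then each letter acts in the same way for $x$ and $x'$
on vectors of level less than $k$. Hence for $g\in F$ of word length $|g|$
\begin{equation}\label{local}
\pi_x(g)-\pi_{x'}(g)=P_{k+1-|g|}\big(\pi_x(g)-\pi_{x'}(g)\big)P_{k+1-|g|}.
\end{equation}

The letters $\ell_i$ generate $\EL_3(\F_2[\tau])$. The span of $v_1,\dots,v_j$ is
a free module of rank one over the local ring $\F_2[\tau]/(\tau^j)$, and $O_j$
consists of the triples that have a unit coordinate. So the orbits of
$\EL_3(\F_2[\tau])$ are exactly the sets $O_j$. By property (T) there is an absolute
constant $g_0>0$ such that
\begin{equation}\label{g0}
\textstyle\sum_i(1-\ell_i)\ge g_0\quad\mbox{on the orthogonal complement of radial functions.}
\end{equation}
By property (T) for $\EL_3(R_*)$ there is $g_1=g_1(d)>0$ such that for all $x$
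\begin{equation}\label{g1}
\textstyle\frac1d\sum_{s\ne m}(1-s)\ge g_1\quad
\mbox{in representations without $\Gamma_x$-invariant vectors.}
\end{equation}
In particular (\ref{g1}) holds on $\chi_0^\perp=\ell^2(V\setminus\{0\})$.

The involution $e_{12}(\sigma_I)$ moves $y\in O_j$ to $O_{j+1}$ exactly when
$j\in I$ and $v_j$ occurs in the second coordinate of $y$. For $j\in I$ there
are $4\cdot8^{j-1}$ such $y$. So for a radial function $f=\sum\alpha_j\chi_j$
\begin{equation}\label{radial}
\la(1-e_{12}(\sigma_I))f,f\ra=\sum_{j\in I}q_j,\qquad
q_j=\frac47\Big|\alpha_j-\frac{\alpha_{j+1}}{\sqrt8}\Big|^2 .
\end{equation}
The Cauchy--Schwarz and triangle inequalities give, for $k\ge1$,
\begin{equation}\label{hardy}
q_k\le\|P_kf\|^2,\qquad
\sum_{j\ge k}q_j\ge\frac47\Big(1-\frac1{\sqrt8}\Big)^2\|P_kf\|^2\ge\frac15\|P_kf\|^2 .
\end{equation}

\begin{notation}\label{const}
Given an integer $K\ge1$, put
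$$
H=62K,\qquad d=12KH^2,\qquad \delta=\frac1{72KH^2}.
$$
Choose an integer $N\ge(6K(H+1)+1)/(\delta g_0)$. Choose $0<\eps\le g_1/(8K)$
such that $1/(d\eps)$ is an integer, and put $\eta=\delta\eps^2$. The
{\it standard weights} are
$$
\bar c_{\ell_i}=N,\qquad \bar c_{u_0}=1,\qquad
\bar c_{u_1}=\dots=\bar c_{u_d}=1/d,\qquad \bar c_m=\eps .
$$
Let ${\mathcal B}\subset\ell^1(F)$ be the Banach algebra with the norm
$\|W\|_{\mathcal B}=\sum_g|W(g)|H^{2|g|}$.
\end{notation}

\begin{definition}
An element $D\in{\mathcal B}$ is {\it admissible} if
$$
D=\sum_{s\in\A}c_s(1-s)+W,\qquad \bar c_s\le c_s\le K\bar c_s,\quad
W=W^*,\quad \|W\|_{\mathcal B}\le\eta .
$$
\end{definition}

\begin{proposition}\label{stable}
For admissible $D$ put $E(x)=\gap(G_x,D)$. Then
\begin{enumerate}
\item $c_m/4\le E(x)\le2K\eps$ for all $x$;
\item the functions $E$, for all admissible $D$, form an equicontinuous family on $X$;
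\item $E$ is overlapping and $E({\bf 0})<E({\bf d})$.
\end{enumerate}
\end{proposition}

Proposition \ref{interval} follows from this with $K=1$, $W=0$ and Lemma \ref{greedy}.

\section{Estimates for the lowest eigenvector}

Fix an admissible $D$ and $x\in X$. Write $A=\pi_x(D)=A_0+B+W$, where $A_0$
collects the terms $c_s(1-s)$ with $s=\ell_i$, and $B$ those with $s=u_i$ or $s=m$.
Then $0\le B\le6K$.

\begin{lemma}\label{ground}
The number $E=E(x)$ is the bottom of the spectrum of $A$ and is an eigenvalue.
It satisfies $c_m/4\le E\le2K\eps$, and $\la(A-E)f,f\ra\ge\frac14g_1\|f\|^2$ for $f\perp\chi_0$.
\end{lemma}
{\bf Proof.}
All letters except $m$ fix $0$, so
$\la A\chi_0,\chi_0\ra\le c_m+\eta\le2K\eps\le g_1/4$. By (\ref{g1}) the quadratic
form of $D$ is at least $g_1-\eta\ge g_1/2$ on unit vectors of $\chi_0^\perp$.
Hence the spectral projection of $A$ for $(-\infty,g_1/2)$ has rank one. The same
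lower bound $g_1/2$ holds in every representation of $G_x$ without
$\Gamma_x$-invariant vectors. So by Lemma \ref{double} the lowest eigenvalue of $A$ is $E$.

Finally, let $f=\alpha\chi_0+f'$ be a unit vector with $f'\perp\chi_0$. Then
$$
\la(1-m)f,f\ra\ge|f(0)-f(m0)|^2\ge|\alpha|^2/2-\|f'\|^2 .
$$
Thus $\la Af,f\ra\ge c_m|\alpha|^2/2+(g_1-c_m)\|f'\|^2-\eta\ge c_m/2-\eta\ge c_m/4$.
\hfill$\square$

\medskip
Let $\psi$ be a unit eigenvector for $E$. Write $\psi=\psi^0+\psi'$, where
$\psi^0=\sum\alpha_j\chi_j$ is the radial part, and put $T_j=\|P_j\psi\|$.
We bound the tails $T_j$ first from above and then from below.

\begin{lemma}\label{above}
For $n\ge1$ we have $T_n\le\frac4{g_1n}\sum_g|D(g)||g|$.
\end{lemma}
{\bf Proof.}
Let $\phi$ be multiplication by $\min(|y|/n,1)$. Then
$\|[\pi_x(g),\phi]\|\le|g|/n$ and $(A-E)\phi\psi=[A,\phi]\psi$. Since
$\phi\psi\perp\chi_0$, Lemma \ref{ground} gives
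$\frac14g_1\|\phi\psi\|\le\|[A,\phi]\|$. It remains to note that $T_n\le\|\phi\psi\|$.
\hfill$\square$

\begin{lemma}\label{below}
We have $\eps\le HT_1$. For all $j\ge1$ and $n\ge0$,
$$
T_{j-n}\le\eps^{-1}H^nT_j,\qquad \|P_j\psi'\|\le\delta T_j,\qquad T_j\le HT_{j+1}.
$$
\end{lemma}
{\bf Proof.}
Note that $\|B-E\|\le6K$ and that $A_0$ kills radial functions.

{\bf Base.} Take the scalar product of $(A-E)\psi=0$ with $\chi_1$. Since
$\la(B-E)\chi_0,\chi_1\ra=-c_m/\sqrt7$, we get
$\eps|\alpha_0|\le\sqrt7(6KT_1+\eta)$. Hence
$$
\eps\le\eps|\alpha_0|+\eps T_1\le17KT_1+3\eta .
$$
As $\eta\le\eps/6$, this gives $\eps\le34KT_1\le HT_1$.

{\bf Induction step.} Let $j\ge1$ and suppose that $T_i\le HT_{i+1}$ for $1\le i<j$.
Together with the base, and with $T_i=1$ for $i\le0$, this gives the first inequality.
Therefore
$$
\|P_jW\psi\|\le\sum_g|W(g)|T_{j-|g|}\le\eps^{-1}\eta T_j\le\delta T_j .
$$
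Next, $\|P_j(B-E)\psi\|$ is at most $6KT_{j-1}$ if $j\ge2$, and at most
$6KT_1+K\eps$ if $j=1$. In both cases it is at most $6K(H+1)T_j$. The operator
$A_0$ commutes with $P_j$, so
$$
A_0P_j\psi'=-P_j(B-E+W)\psi .
$$
By (\ref{g0}) we obtain $Ng_0\|P_j\psi'\|\le(6K(H+1)+1)T_j$, which gives the second inequality.

Now write $P_j\psi=\alpha_j\chi_j+r$, where $\|r\|\le\delta T_j+T_{j+1}$.
All the numbers $\la s\chi_j,\chi_{j+1}\ra$ are non-negative, and the one for
$s=u_0$ equals $4/(7\sqrt8)>1/5$. So $|\la(B-E)\chi_j,\chi_{j+1}\ra|\ge1/5$.
Take the scalar product of $(A-E)\psi=0$ with $\chi_{j+1}$. The levels below $j$
do not contribute to $\la(B-E)\psi,\chi_{j+1}\ra$, and we get
$|\alpha_j|/5\le6K\|r\|+\delta T_j$. Hence
$$
T_j\le|\alpha_j|+\|r\|\le36K\delta T_j+31KT_{j+1}.
$$
Since $36K\delta\le1/2$, we conclude that $T_j\le62KT_{j+1}$.
\hfill$\square$

\section{Changing the digits. Proof of Proposition \ref{stable}}

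Part 1 is contained in Lemma \ref{ground}. Suppose that $x$ and $x'$ agree at all
positions less than $k$. Let $\psi$, $\psi^0$ and $T_j$ refer to $x'$, and let
$q_j$ be the numbers (\ref{radial}) for $f=\psi^0$. Using $\psi$ as a test vector for $x$ we get
\begin{equation}\label{test}
E(x)-E(x')\le\la(\pi_x(D)-\pi_{x'}(D))\psi,\psi\ra .
\end{equation}

{\bf Proof of 2.}
By (\ref{local}) the right side of (\ref{test}) is at most $2\sum_g|D(g)|T_{k-|g|}^2$.
The sums $\sum|D(g)||g|$ are bounded over all admissible $D$. So by Lemma
\ref{above} this expression tends to $0$ as $k\to\infty$, uniformly in $D$, $x$ and $x'$.
The roles of $x$ and $x'$ can be exchanged.

{\bf Proof of 3.}
By (\ref{local}) and Lemma \ref{below}, the contribution of $W$ to (\ref{test}) is at most
$$
2\sum_g|W(g)|T_{k-|g|}^2\le2\eps^{-2}\eta T_k^2=2\delta T_k^2 .
$$
The remaining contribution is $\la Z\psi,\psi\ra$, where
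$$
Z=\sum_{i=1}^dc_{u_i}\big(\pi_{x'}(u_i)-\pi_x(u_i)\big).
$$
We have $Z=P_kZP_k$ and $\|Z\|\le2K$. By Lemma \ref{below}, replacing $\psi$ with
$\psi^0$ changes $\la Z\psi,\psi\ra$ by at most $4K\delta T_k^2$. Put
$c(i)=c_{u_1}+\dots+c_{u_i}$, with $c(0)=0$. Formula (\ref{radial}) now gives
\begin{equation}\label{compare}
E(x)-E(x')\le\sum_{j\ge k}\big(c(x_j)-c(x'_j)\big)q_j+6K\delta T_k^2 .
\end{equation}
Here $c(i+1)-c(i)\le K/d$ and $c(d)\ge1$. By (\ref{hardy}) and Lemma \ref{below}
we have $q_k\le T_k^2$ and, for every $n\ge1$,
$$
\sum_{j\ge n}q_j\ge\frac{1-\delta^2}5T_n^2\ge\frac16T_n^2 .
$$

Take $x=(x_1,\dots,x_{k-1},i+1,0,0,\dots)$ and $x'=(x_1,\dots,x_{k-1},i,d,d,\dots)$.
Since $T_{k+1}\ge T_k/H$, inequality (\ref{compare}) yields
$$
E(x)-E(x')\le\Big(\frac Kd-\frac1{6H^2}+6K\delta\Big)T_k^2=0 .
$$
So $E$ is overlapping. For $x={\bf 0}$, $x'={\bf d}$ and $k=1$ it yields
$$
E({\bf 0})-E({\bf d})\le(6K\delta-1/6)T_1^2<0,
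$$
because $T_1\ge\eps/H$.
\hfill$\square$

\section{Proof of Theorem \ref{all}}

We need to pass from a weighted average over generators to a maximum. We do this
with a generating set so symmetric that the two agree (compare \cite{PZ}).

\begin{lemma}\label{sym}
Let $G$ be an infinite perfect group. Let $\mu$ be a symmetric probability measure
with rational values, whose support is finite, generates $G$ and contains $1$.
Suppose that $\mu$ is a positive operator in every representation, and that
$\rho=1-\gap(G,1-\mu)$ lies in $(0,1)$. Then for some $n$ the group
$G^n\rtimes\Sym(n)$ has a finite symmetric generating set with spectral gap
$1-\rho$ and Kazhdan constant $\sqrt{2(1-\rho)}$.
\end{lemma}
{\bf Proof.}
The group $G$ has property (T), and $\|\mu\|\le\rho$ in representations without
invariant vectors. Let $l$ be the size of the support. As $G$ is not cyclic, $l\ge3$.

Take a tuple of length $k$ whose set of entries is the support of $\mu$. We claim that
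the elements $\omega'\omega^{-1}$, where $\omega,\omega'$ are rearrangements of
it, generate $G^k$. Indeed, for $i\ne j$ and $s$ in the support, one of them has $s$
at place $i$, $s^{-1}$ at place $j$, and $1$ elsewhere. These elements generate a
subgroup supported on $\{i,j\}$ that projects onto $G$ at $i$. The commutators of
the subgroups for $\{i,j\}$ and $\{i,j'\}$ generate the $i$-th factor, since $G$ is perfect.

Let $U$ be the average of all orderings of the support, viewed as elements of
$G^l$. By the claim and property (T) for $G^l$, applied to $UU^*$, there is
$\vartheta<1$ such that $\|U\|\le\vartheta$ in representations of $G^l$ without
invariant vectors. Let $p_0>0$ be the probability that $l$ independent samples
from $\mu$ are all distinct. Fix $r$ such that $(1-p_0+p_0\vartheta)^r<\rho$.

Let $n$ be large and such that $n\mu$ has integer values. Let $\Omega\subset G^n$
consist of the tuples in which every $g$ occurs $n\mu(g)$ times, and put
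$S=\Omega\cdot\Sym(n)$. This set is symmetric, and it generates by the claim.
Its average is $TP$, where $T$ is the average of $\Omega$ and $P$ is the
projection onto $\Sym(n)$-invariant vectors. The operators $T$ and $P$ commute.
As $n\to\infty$, the law of any $rl$ coordinates of a uniform element of $\Omega$
tends to $\mu^{\otimes rl}$.

Consider a representation of $G^n\rtimes\Sym(n)$ without invariant vectors. Under $G^n$ it
splits into subspaces $\Hh_J$, $J\subset\{1,\dots,n\}$. On $\Hh_J$ the factors outside $J$
act trivially, and each factor in $J$ acts without invariant vectors.
\begin{itemize}
\item On $\Hh_\emptyset$ we have $P=0$.
\item If $|J|=1$, then $\|T\|\le\rho$ on $\Hh_J$.
\item If $2\le|J|<rl$, then $\|T\|\le\rho^2+o(1)$ on $\Hh_J$.
\item If $|J|\ge rl$, choose $r$ disjoint blocks of size $l$ in $J$. Partition
$\Omega$ into orbits under permutations inside the blocks. The average over an
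orbit is the product of a unitary and of $r$ averages, one for each block. A block with
distinct entries contributes a factor of norm at most $\vartheta$. Hence
$\|T\|\le(1-p_0+p_0\vartheta)^r+o(1)$ on $\Hh_J$.
\end{itemize}
The error terms depend only on $n$. So $\|TP\|\le\rho$ for large $n$. The
spectral gap is therefore at least $1-\rho$, and the Kazhdan constant is at least $\sqrt{2(1-\rho)}$.

Conversely, let $\xi$ be a unit vector in a representation $\Hh$ of $G$ without
invariant vectors. The group $G^n\rtimes\Sym(n)$ acts on the direct sum $\Hh^n$
without invariant vectors. The unit vector $\ti\xi=n^{-1/2}(\xi,\dots,\xi)$ satisfies
$\la s\ti\xi,\ti\xi\ra=\la\mu\xi,\xi\ra$ for every $s\in S$, and this number can
be made arbitrarily close to $\rho$.
\hfill$\square$

\medskip
{\bf Proof of the theorem.}
Let $\rho=1-\kappa^2/2$, and let $D=\sum c_s(1-s)$ be as in Proposition \ref{interval}.
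For large $k$ we can choose a rational $q>0$ such that $q\sum c_s\le1/2$ and
$$
t=(1-\rho^{1/k})/q\in[t_0,t_1].
$$
Take $G$ with $\gap(G,D)=t$. Then $1-qD$ is a probability measure and a positive
operator. The measure $\mu=(1-qD)^k$ satisfies the assumptions of Lemma \ref{sym},
with $1-\gap(G,1-\mu)=(1-qt)^k=\rho$.
\hfill$\square$

\section{Proof of Theorem \ref{two}}

We place the letters at distant coordinates of a wreath product and combine them into
one generator, as in the embedding theorem of B.~H. and H.~Neumann \cite{NN}. The spectral
problem for the wreath product then reduces to an admissible element.

\medskip
{\bf Choice of constants.}
The group $Q=\SL_3(\Z)$ is generated by the matrix $a$ that permutes the basis
cyclically and by $b=e_{12}(1)$. Let $\kappa_0=\kappa(Q,\{a,b\})\in(0,\sqrt2)$.
For $w\in[0,1]$ put
$$
\Delta_w=w(2-a-a^{-1})+(1-w)(2-b-b^{-1}),\qquad \gamma(w)=\min(w,1-w)\kappa_0^2 .
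$$
Then $\gamma(w)\le\Delta_w\le4$ in representations of $Q$ without invariant vectors. Put
$$
w_0=\kappa_0^2/120,\qquad J=[w_0,1-w_0],\qquad \gamma=\gamma(w_0),\qquad
K=\lceil10/\gamma\rceil ,
$$
and use Notation \ref{const} for this $K$. Let $s_1,\dots,s_r$ be a list of letters
in which $s$ occurs $\bar c_s/\eps$ times. In particular $m$ occurs once.

For $w\in J$ let $Y={\rm diag}\big(2(1-w)(1-s_i)\big)$, an $r\times r$ matrix over ${\mathcal B}$.
For a real symmetric $r\times r$ matrix $C$, let $D(C,w)$ be the sum of the entries
of the self-adjoint matrix $Y(1+CY)^{-1}$, when the inverse exists. Suppose that $C$ is diagonal and
\begin{equation}\label{diag}
0\le C_{ii}\le2/\gamma(w).
\end{equation}
Since $(1-s)^2=2(1-s)$, the inverse exists and
$$
D(C,w)=\sum_i\beta_i(1-s_i),\qquad
\beta_i=\Big(\frac1{2(1-w)}+2C_{ii}\Big)^{-1}\in[\gamma(w)/5,\,2].
$$
So $(5\eps/\gamma)D(C,w)$ is admissible with $W=0$. By compactness and continuity of
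inversion there is $\eta'>0$ with the following property. On the set of pairs
$(C,w)$ that satisfy (\ref{diag}) and $|C_{ij}|\le\eta'$ for $i\ne j$, the element
$D(C,w)$ is defined and depends continuously on $(C,w)$, and $(5\eps/\gamma)D(C,w)$ is
admissible, with the weights $c_s$ given by the diagonal part of $C$. For such pairs
Proposition \ref{stable} gives
\begin{equation}\label{bounds}
\gamma(w)/20\le\gap(G_x,D(C,w))\le K\gamma .
\end{equation}

\medskip
{\bf The groups.}
Let $\Theta_\infty$ be the projective plane over $\mathbb Q$. For a prime $p$ let
$\Theta_p$ be the projective plane over $\F_p$, and $n_p=|\Theta_p|=p^2+p+1$.
Reduction modulo $p$ is $Q$-equivariant, and it is injective on any given finite set when $p$ is
large. The action of $Q$ on $\Theta_p$ is doubly transitive, and $\ell^2(\Theta_\infty)$
has no invariant vectors.

Choose points $\theta_i=[k_i:0:1]$, $1\le i\le r$, with $k_i\in4\Z$ and $k_1=0$.
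They are fixed by $b$. Take a polynomial within $\eta'/2$ of the function $1/t$ on $[\gamma,4]$,
and choose the points so that their mutual distances in the Schreier graph of
$\Theta_\infty$ exceed its degree. Then the matrix
$$
C^\infty_{ij}(w)=\la\Delta_w^{-1}{\bf 1}_{\theta_j},{\bf 1}_{\theta_i}\ra,\qquad w\in J,
$$
satisfies (\ref{diag}), and its off-diagonal entries are at most $\eta'/2$ in absolute value.

Let $\Pi$ be the projection of $\ell^2(\Theta_p)$ onto the functions of mean zero. For $0\le t\le\gamma/2$ put
$$
C^{p,t}_{ij}(w)=\la(\Delta_w-t)^{-1}\Pi{\bf 1}_{\theta_j},\Pi{\bf 1}_{\theta_i}\ra .
$$
This matrix also satisfies (\ref{diag}). For a fixed polynomial $\phi$ and large $p$, the number
$\la\phi(\Delta_w)\Pi{\bf 1}_{\theta_j},\Pi{\bf 1}_{\theta_i}\ra$ differs from
$\la\phi(\Delta_w){\bf 1}_{\theta_j},{\bf 1}_{\theta_i}\ra$, computed in $\ell^2(\Theta_\infty)$,
by $\phi(0)/n_p$. By polynomial approximation, $C^{p,t}(w)\to C^\infty(w)$ uniformly on $J$ as
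$p\to\infty$ and $t\to0$. Put
$$
D^{p,t}_w=D(C^{p,t}(w),w),\qquad D^\infty_w=D(C^\infty(w),w),\qquad
E_w(x)=\gap(G_x,D^\infty_w).
$$
Then $D^{p,t}_w\to D^\infty_w$ in norm, uniformly on $J$.

Let $\ti G=G_x^{\Theta_p}\rtimes Q$. Let $h\in G_x^{\Theta_p}$ have the coordinate $s_i$ at
$\theta_i$ for each $i$, and $1$ elsewhere. Put $\ti b=hb$, and define $\ti\Delta_w$ in the same way as
$\Delta_w$, with $\ti b$ in place of $b$.

\begin{lemma}\label{words}
There are words in $a,\ti b$, independent of $x$ and of the large prime $p$, that
represent $b$ and each letter placed at the coordinate $\theta_1$. In particular,
$a$ and $\ti b$ generate $\ti G$.
\end{lemma}
{\bf Proof.}
The involution $h$ commutes with $b$, so $\ti b^2=e_{12}(2)$. Conjugating by $a$
and taking commutators, we obtain $e_{13}(4)$ and $e_{21}(4)$. Let $g$ be a power of
$e_{13}(4)$ that moves the set $\{\theta_i\}$ off itself. Since $g$ commutes with $b$, the element
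$$
h'=\ti bg\ti b^{-1}g^{-1}=h\cdot ghg^{-1}
$$
lies in $G_x^{\Theta_p}$, is supported on the line $\{[*:0:*]\}$, and has $s_i$ at $\theta_i$.
So $e_{13}(-k_i)h'e_{13}(k_i)$ is supported on the same line and has $s_i$ at $\theta_1$.

The matrix $e_{21}(4)$ fixes $\theta_1$ and moves all other points of this line off
the line. Take two words in the elements just constructed, and conjugate the second by $e_{21}(4)$.
The commutator of the results is supported at $\theta_1$. Each letter is a fixed product of
commutators in $G_*$, so we obtain every letter at $\theta_1$. Conjugating by the
$e_{13}(k_i)$ we obtain $h$, and hence $b$.
\hfill$\square$

\medskip
{\bf Induced representations.}
If $\Hh$ is a representation of $G_x$ without invariant vectors, then $\ti G$ acts
on $\ell^2(\Theta_p;\Hh)$ without invariant vectors. We call such representations
{\it induced}. Let $\iota f=(f(\theta_1),\dots,f(\theta_r))$. Since $b$ fixes each $\theta_i$,
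$$
\la\ti\Delta_wf,f\ra=\la\Delta_wf,f\ra+\la Y\iota f,\iota f\ra .
$$
Write $f=z+\zeta$, where $z\in\Hh$ is constant and $\zeta$ has mean zero. Put ${\bf z}=(z,\dots,z)\in\Hh^r$. Then
$$
\la(\ti\Delta_w-t)f,f\ra=-tn_p\|z\|^2+
\Big[\la(\Delta_w-t)\zeta,\zeta\ra+\la Y({\bf z}+\iota\zeta),{\bf z}+\iota\zeta\ra\Big].
$$
The bracket is a uniformly convex function of $\zeta$. At its minimum the vector
$v={\bf z}+\iota\zeta$ satisfies $(\Delta_w-t)\zeta=-\Pi\iota^*Yv$. Hence
$(1+CY)v={\bf z}$ for $C=C^{p,t}(w)$, and
\begin{equation}\label{schur}
\mbox{the minimum of the bracket is }\ \la Yv,{\bf z}\ra=\la D^{p,t}_wz,z\ra .
\end{equation}
The same computation applies to $\zeta\in\ell^2(\Theta_\infty;\Hh)$, with $t=0$ and
with $D^\infty_w$ in place of $D^{p,t}_w$. There $\Hh$ can be any representation of $F$.
From (\ref{schur}) we get two implications:
\begin{align}
\gap(G_x,D^{p,t}_w)\ge tn_p&\ \Longrightarrow\ \ti\Delta_w\ge t\mbox{ in all induced representations},\label{imp1}\\
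\gap(G_x,D^{p,t}_w)\le tn_p&\ \Longrightarrow\ \gap(\ti G,\ti\Delta_w)\le t.\label{imp2}
\end{align}

The other representations have a larger gap.

\begin{lemma}\label{other}
Let $p$ be large enough. Then for all $x\in X$ and $w\in J$, every representation of
$\ti G$ without invariant vectors is a direct sum of an induced representation and a
representation in which $\ti\Delta_w\ge\frac32E_w(x)/n_p$.
\end{lemma}
{\bf Proof.}
Let $\nu_\theta$ be the projection onto the orthogonal complement of the vectors
fixed by the copy of $G_x$ at $\theta$. These projections commute with each other, and
$\nu=\sum_\theta\nu_\theta$ commutes with $\ti G$. So we may assume that $\nu$ is an integer scalar $k$.

By Lemma \ref{words} and property (T) for $Q$, in representations without
$Q$-invariant vectors $\ti\Delta_w$ is bounded below by a positive constant
independent of $p$, $x$ and $w\in J$. By (\ref{bounds}) this settles the case $k=0$.

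Let $k=1$. The vectors in the range of $\nu_{\theta_1}$ that are fixed by the stabilizer of
$\theta_1$ in $Q$ form a representation $\Hh$ of $G_x$ without invariant vectors.
The translates of $\Hh$ span a copy of $\ell^2(\Theta_p;\Hh)$, which contains all
$Q$-invariant vectors. The previous bound applies to its complement.

Suppose that the statement fails for a sequence of primes, with parameters
$x_p$, $w_p$ and $k_p\ge2$. Then there are unit vectors $\xi$, depending on $p$, such that
$n_p\la\ti\Delta_{w_p}\xi,\xi\ra<\frac32E_{w_p}(x_p)$. Let $\xi^0$ be the
$Q$-invariant part of $\xi$. By Proposition \ref{stable} the Kazhdan constants of the groups $G_x$
with respect to the letters are bounded away from zero. So Lemma \ref{words} shows that
$\|\xi-\xi^0\|$ and $\|\nu_{\theta_1}\xi\|$ are $O(n_p^{-1/2})$. Hence the vectors
$$
\zeta=\sqrt{n_p}\,(\xi-\xi^0),\qquad z_\theta=\sqrt{n_p}\,\nu_\theta\xi^0
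$$
are bounded, and $gz_\theta=z_{g\theta}$ for $g\in Q$. Double transitivity gives
$$
\|z_\theta\|^2=k_p\|\xi^0\|^2,\qquad
\|\nu_{\theta'}z_\theta\|^2=\frac{k_p(k_p-1)}{n_p-1}\|\xi^0\|^2\quad(\theta'\ne\theta).
$$
So $k_p$ is bounded, and $\nu_{\theta'}z_\theta\to0$.

Pass to the ultraproduct of the Hilbert spaces along a non-principal ultrafilter.
Let $w$, $k\ge2$ and $E>0$ be the limits of $w_p$, $k_p$ and $E_{w_p}(x_p)$. On the
ultraproduct we have an action of $Q$ and commuting actions of copies $F_\theta$ of $F$,
$\theta\in\Theta_\infty$, which are permuted by $Q$. We keep the notation $\zeta$, $z_\theta$, $\nu_\theta$ for the limits.
Let $\Hh_\theta$ be the closed span of $F_\theta z_\theta$. On this space $\nu_\theta=1$,
while for $\theta'\ne\theta$ we have $\nu_{\theta'}=0$ and $F_{\theta'}$ acts trivially.
So the spaces $\Hh_\theta$ are orthogonal, and their sum is an invariant subspace
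$\ell^2(\Theta_\infty;\Hh)$. In it $z_\theta$ is the copy at $\theta$ of one vector
$z\in\Hh$, with $\|z\|^2=k$. For each $p$ the range of $\nu_{\theta_1}$ is a
representation of $G_{x_p}$ without invariant vectors. Therefore
$$
\la D^\infty_wz,z\ra\ge E\|z\|^2\ge2E .
$$

On the other hand, expanding $h-1$ as a telescoping sum, we see that the limit of
$\sqrt{n_p}(\ti b\xi^0-\xi^0)$ is $\sum_i(s_i-1)z_{\theta_i}$, where $s_i$ acts through $F_{\theta_i}$. Thus
$$
w\|a\zeta-\zeta\|^2+(1-w)\Big\|\ti b\zeta-\zeta+\sum_i(s_i-1)z_{\theta_i}\Big\|^2\le\frac32E .
$$
Projecting $\zeta$ onto $\ell^2(\Theta_\infty;\Hh)$ does not increase the left side.
After this projection the left side equals
$\la\Delta_w\zeta,\zeta\ra+\la Y({\bf z}+\iota\zeta),{\bf z}+\iota\zeta\ra$.
By (\ref{schur}) for $\Theta_\infty$ it is at least $\la D^\infty_wz,z\ra\ge2E$. This is a contradiction.
\hfill$\square$

\medskip
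{\bf Proof of the theorem.}
By Proposition \ref{stable} we can choose $\alpha$ and $\beta$ such that
$$
0<\max_{w\in J}E_w({\bf 0})<\alpha<\beta<\max_{w\in J}E_w({\bf d}).
$$
Let $p$ be large and let $t\in[\alpha/n_p,\beta/n_p]$. By the same proposition the function
$$
f(x)=\max_{w\in J}\gap(G_x,D^{p,t}_w)
$$
is continuous and overlapping. Since $D^{p,t}_w$ is close to $D^\infty_w$, we have
$f({\bf 0})\le tn_p\le f({\bf d})$. By Lemma \ref{greedy} there is $x$ with $f(x)=tn_p$.
We claim that $\kappa(\ti G,\{a,\ti b\})^2=t$ for this $x$. By Lemma \ref{minimax} we must show that
$$
\max_{0\le w\le1}\gap(\ti G,\ti\Delta_w)=t .
$$

Let $w\in J$ attain the maximum in the definition of $f(x)$. Then
$tn_p=E_w(x)+o(1)$ as $p\to\infty$, so $tn_p\le\frac32E_w(x)$ by (\ref{bounds}). Now (\ref{imp1})
and Lemma \ref{other} give $\gap(\ti G,\ti\Delta_w)\ge t$.

For every $w\in J$ we have $\gap(\ti G,\ti\Delta_w)\le t$ by (\ref{imp2}). For $w\notin J$ we
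use two test vectors in $\ell^2(\Theta_p;\ell^2(V))$. The constant function with value $\chi_0$
is fixed by $a$, and $\ti b$ moves it by $\sqrt2$. If we replace its value with zero at the only point
$\theta_i$ with $s_i=m$, the new function is fixed by $\ti b$, and $a$ moves it by at most $\sqrt2$. Hence
$$
\gap(\ti G,\ti\Delta_w)\le\frac{2\min(w,1-w)}{n_p-1}\le\frac{3w_0}{n_p}\le t .
$$
The last inequality holds because (\ref{bounds}) for $w=1/2$ gives
$tn_p=f(x)\ge\kappa_0^2/40=3w_0$. This proves the claim.

The ratio of consecutive primes tends to $1$. So the intervals
$[\alpha/n_p,\beta/n_p]$, for large $p$, cover all sufficiently small positive numbers.
\hfill$\square$

\begin{rem}
The set $\{a^{\pm1},\ti b^{\pm1}\}$ has four elements and the same Kazhdan constant.
By Lemma \ref{minimax}, taking a direct product with $\Z/2\Z$ and adding its generator
increases $\kappa^{-2}$ by $1/4$. So for each $k\ge4$ all sufficiently small numbers are
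Kazhdan constants of $k$-regular Cayley graphs. We do not determine the whole set of
values for a fixed $k$, nor the countable set of values for finitely presented groups.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, {\it Kazhdan's property (T)},
Cambridge University Press, 2008.

\bibitem{CMS} D. Cartwright, W. M\l otkowski, T. Steger, Property (T) and
$\ti A_2$ groups, Ann. Inst. Fourier 44 (1994), 213--248.

\bibitem{Er} A. Erschler, Growth rates of small cancellation groups, in
{\it Random walks and geometry}, de Gruyter, 2004.

\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative
universal lattices, Invent. Math. 179 (2010), 303--347.

\bibitem{FK} K. Fujiwara, Y. Kabaya, Computing Kazhdan constants by semidefinite
programming, arXiv:1703.04555.

\bibitem{GLY} T. Gelander, A. Lubotzky, J. Yao, Small Kazhdan constants for small
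generating sets of linear groups, arXiv:2609.36098.

\bibitem{GZ} T. Gelander, A. \.Zuk, Dependence of Kazhdan constants on generating
subsets, Israel J. Math. 129 (2002), 93--98.

\bibitem{HV} P. de la Harpe, A. Valette, {\it La propri\'et\'e (T) de Kazhdan pour
les groupes localement compacts}, Ast\'erisque 175 (1989).

\bibitem{KK} M. Kaluba, D. Kielak, Kazhdan constants for Chevalley groups over the
integers, arXiv:2306.12358.

\bibitem{Kas} M. Kassabov, Kazhdan constants for $\SL_n(\Z)$, arXiv:math/0311487.

\bibitem{KP} M. Kassabov, I. Pak, Monotone parameters on Cayley graphs of finitely
generated groups, arXiv:2404.10870.

\bibitem{LY} A. Lubotzky, J. Yao, Non uniform Kazhdan constant for linear groups,
arXiv:2608.03561.

\bibitem{Mar} S. Martineau, The set of connective constants of Cayley graphs
contains a Cantor space, Combin. Probab. Comput. 26 (2017).

\bibitem{NN} B. H. Neumann, H. Neumann, Embedding theorems for groups,
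J. London Math. Soc. 34 (1959), 465--479.

\bibitem{PZ} I. Pak, A. \.Zuk, On Kazhdan constants and mixing of random walks,
Int. Math. Res. Not. (2002).

\bibitem{Sh} Y. Shalom, Bounded generation and Kazhdan's property (T),
Publ. Math. IH\'ES 90 (1999), 145--168.

\bibitem{TZ} O. Tamuz, T. Zheng, On the spectrum of asymptotic entropies of random
walks, preprint, 2019.

\end{thebibliography}

\end{document}
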